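\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}

\title[Complete K\"ahler--Einstein metrics and balanced metrics]{Every complete negative K\"ahler--Einstein metric is a limit of balanced metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete K\"ahler--Einstein metric of negative Ricci curvature is a limit of Bergman-type metrics built from the complex structure alone. They are obtained by iterating the Bergman kernel of $K_X^k$ at a fixed level $k$, starting from the Narasimhan--Simha metric, and they converge strongly in $L^1_{\rm loc}$ as $k\to\infty$. Nothing is assumed about the curvature tensor, the injectivity radius or the volume. The result covers all bounded pseudoconvex domains. It also covers cusp metrics, for which we show that Tsuji's original iteration can fail. The main step is a density theorem for $L^{2/k}$-integrable pluricanonical forms.
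\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Aubin~\cite{Aub} and Yau~\cite{Yau78}, a compact manifold with ample canonical bundle carries a unique K\"ahler--Einstein metric. This metric depends only on the complex structure, and Yau asked whether it can be recovered from pluricanonical forms~\cite{Yau87}. There are two answers in the compact case, both based on Bergman kernels. Tsuji~\cite{Tsu10} uses the kernel of $K_X^k$ as a weight for $K_X^{k+1}$ and iterates; see also \cite{SW,Ber09}. Donaldson~\cite{Don} keeps the level $k$ fixed and considers the fixed points of the iteration, called canonically balanced metrics. Their convergence as $k\to\infty$ is studied in \cite{Ber09,Kel,BBGZ,Bm}.

Many non-compact manifolds carry a complete K\"ahler--Einstein metric of negative Ricci curvature. Examples are all bounded pseudoconvex domains \cite{CY,MY} and the complements of normal crossing divisors $D$ with $K+D$ ample \cite{Kob,TY}; see \cite{Yin} for a recent existence theorem. Yau's question has been treated for strongly pseudoconvex domains by Tsuji~\cite{Tsu13}, for uniformly squeezing domains by Yoo~\cite{Yoo}, and for manifolds of bounded geometry by Dang and T\^o~\cite{DT}. These works rest on an expansion of the Bergman kernel which is uniform on the whole manifold. No such expansion holds in general. In this paper we answer the question for \emph{all} complete K\"ahler--Einstein manifolds of negative Ricci curvature.

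\medskip
We work with the Monge--Amp\`ere equations considered in \cite{DT}. Let $X$ be a connected complex manifold of dimension $n$, let $L$ be a line bundle with a smooth metric $e^{-\phi_L}$, and let $\Omega$ be a smooth positive volume form. We put $\ddc=\frac{i}{2\pi}\partial\dbar$ and $\Ric(\Omega)=-\ddc\log\Omega$. The equation is
\begin{equation}\label{eq:MA}
(\ddc\phi_\infty)^n=e^{\phi_\infty-\phi_L}\,\Omega .
\end{equation}
Weights $\phi$ on $L$ are always Borel and locally bounded above, and may take the value $-\infty$. Set $\mu_\phi=e^{\phi-\phi_L}\Omega/n!$ and
\begin{gather*}
\K_{k,\phi}(x)=\sup\Big\{|s(x)|^2:\ s\in H^0(X,L^k),\ \int_X|s|^2e^{-k\phi}\,d\mu_\phi\le1\Big\},\\
\beta_k(\phi)=\frac1k\log\big(k^{-n}\K_{k,\phi}\big).
\end{gather*}
The weight $\phi$ is \emph{balanced} at level $k$ if $\beta_k(\phi)=\phi$. We start from the Narasimhan--Simha weight~\cite{NS}
\begin{equation}\label{eq:NS}
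\phi_{k,0}=\sup\Big\{\frac1k\log|s|^2:\ s\in H^0(X,L^k),\ \int_X|s|^{2/k}e^{-\phi_L}\frac{\Omega}{n!}\le k^{-n}\Big\}
\end{equation}
and iterate \emph{without changing the level}:
\[
\phi_{k,j+1}=\beta_k(\phi_{k,j}),\qquad j\ge0 .
\]
We shall see that $\phi_{k,j}$ is nondecreasing in $j$, and that there is a largest balanced weight $\phi_k$, which dominates every $\phi_{k,j}$. On a general manifold these weights may be identically $-\infty$.

\begin{theorem}\label{thm:main}
Assume that $\ddc\phi_L+\Ric(\Omega)\ge0$, and that \eqref{eq:MA} has a smooth solution $\phi_\infty$ such that $\omega=\ddc\phi_\infty$ is a complete K\"ahler metric. Let $\psi_k$ be either the largest balanced weight $\phi_k$, or an iterate $\phi_{k,j_k}$ with $j_k\ge k\log k$. Then, for every compact set $E\subset X$, the following hold as $k\to\infty$:
\begin{itemize}
\item[(i)] $\limsup_k\sup_E(\psi_k-\phi_\infty)\le0$, and $\psi_k-\phi_\infty\to0$ in $L^p(E)$ for every $p<\infty$;
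\item[(ii)] the total variation of $\ddc\psi_k-\omega$ on $E$ tends to zero.
\end{itemize}
\end{theorem}

Thus the metrics themselves converge strongly in $L^1_{\rm loc}$, and not only as currents. When $L=K_X$ and $\phi_L=\log\Omega$, the construction does not depend on $\Omega$ and the curvature hypothesis is automatic. This gives the following.

\begin{theorem}\label{thm:KE}
Let $(X,\omega_{\rm KE})$ be any complete K\"ahler manifold with $\Ric(\omega_{\rm KE})=-\omega_{\rm KE}$. The weights $\phi_{k,j}$ and $\phi_k$ on $K_X$ depend only on the complex manifold $X$. With $\psi_k$ as above, we have $e^{\psi_k}\to\omega_{\rm KE}^n$ and $\ddc\psi_k\to\omega_{\rm KE}$ in total variation on every compact set.
\end{theorem}

For a bounded pseudoconvex domain, with no condition on its boundary, Theorem~\ref{thm:KE} produces the Cheng--Yau--Mok metric from the holomorphic functions in $L^{2/k}$ and finitely many weighted Bergman kernels. Unlike in \cite{DT}, the initial weight is not required to be at bounded distance from the unknown solution.

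\begin{remark}
Convergence in Theorem~\ref{thm:KE} is not uniform on $X$ in general (Remark~\ref{rem:cusp}). We do not know whether it is always locally uniform, and we obtain no rate. The hypothesis of Theorem~\ref{thm:main} is equivalent to $\Ric(\omega)\ge-\omega$, and some hypothesis of this kind is necessary. On the unit ball with $\phi_\infty=-a\log(1-|z|^2)$ and $0<a\le n$, no nonzero section is allowed in \eqref{eq:NS}.
\end{remark}

It is not clear a priori that \eqref{eq:NS} involves any nonzero section. H\"ormander's theorem gives $L^2$ sections, and when the volume is infinite $L^{2/k}$-integrability requires much faster decay. The heart of the paper is that integrable sections are abundant. Write $dV=\omega^n/n!$, let $|s|$ be the norm of $s\in H^0(X,L^k)$ for the metric $e^{-k\phi_\infty}$, and put
\[
\rho_k(s)=\int_X\min\big(|s|^2,|s|^{2/k}\big)\,dV .
\]

\begin{theorem}\label{thm:density}
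Under the assumptions of Theorem~\ref{thm:main} there is $\theta\in(0,1)$ with the following property. For every $k\ge2$ and every $s\in H^0(X,L^k)$ with $\int_X|s|^2dV<\infty$, there are $s_m\in H^0(X,L^k)$ such that
\[
\int_X\big(|s_m|^{2\theta/k}+|s_m|^{2/k}\big)\,dV<\infty,\qquad \rho_k(s_m-s)\to0 .
\]
In particular $s_m\to s$ locally uniformly.
\end{theorem}

Let us describe the proofs. A section in $L^{2t/k}$, with $t>1$, is square integrable for a singular weight made from the section itself, and the curvature available for H\"ormander's estimate is then at least $(t-1)\omega$. This device comes from the $L^{2/m}$ extension theorem of Berndtsson and P\u aun~\cite{BP}. An Agmon-type estimate turns this curvature into exponential decay at a rate $c\sqrt{t-1}$. Since volumes grow at most exponentially, the decay lowers $t$ by an amount of order $\sqrt{t-1}$. For $t$ near $1$ this is more than $t-1$, so the procedure crosses the critical value $t=1$. This proves Theorem~\ref{thm:density}.

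From it we build approximate subsolutions of \eqref{eq:MA} which have finite volume and are close to $\phi_\infty$ on a given compact set. We compare them with the iteration in $L^1$, using the trace argument behind Berndtsson's comparison principle for Bergman kernels~\cite{Ber17}. Since their volume is finite, pointwise asymptotics of Bergman kernels suffice, and the geometry at infinity plays no role. The upper bound follows from Jensen's inequality and a barrier in the style of Cheng and Yau~\cite{CY}. The case of near equality in Jensen's inequality gives (ii).

\medskip
The change of scheme is necessary, because Tsuji's iteration cannot raise the order of a pole.

\begin{proposition}\label{prop:cusp}
Let $X$ be the punctured unit disc, $L=K_X$, and let $\phi_{\rm KE}$ be the weight of the complete K\"ahler--Einstein metric. Let $k_0\ge1$ and $\sup_X|\tau_{k_0}-\phi_{\rm KE}|<\infty$, and define $\tau_{k+1}=\beta_k(\tau_k)+c_k$ for $k\ge k_0$, with arbitrary constants $c_k$. Then $\tau_k$ does not converge to $\phi_{\rm KE}$, even in $L^1_{\rm loc}$.
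\end{proposition}

The punctured disc has bounded geometry in the sense of quasi-coordinates used in \cite{DT}. The convergence theorems of \cite{DT} therefore need an additional hypothesis, such as a positive lower bound on the injectivity radius, and do not hold for cusp metrics as stated. The uniform Bergman expansion used there fails at a cusp; compare~\cite{AMM}.

\subsection*{Organization of the paper}
Section~\ref{sec:background} collects notation and standard tools. In Section~\ref{sec:integrable} we prove Theorem~\ref{thm:density} and construct the subsolutions. Theorems~\ref{thm:main} and~\ref{thm:KE} are proved in Section~\ref{sec:convergence}, and Proposition~\ref{prop:cusp} in Section~\ref{sec:cusp}.

\section{Notation and background}\label{sec:background}

\subsection{General notation}
Until Section~\ref{sec:cusp} we keep the assumptions of Theorem~\ref{thm:main} and take $k\ge2$. By \eqref{eq:MA},
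\[
\mu_{\phi_\infty}=dV,\qquad \Ric(\omega)=-\omega+\ddc\phi_L+\Ric(\Omega)\ge-\omega .
\]
Integrals with no indicated domain or measure are taken over $X$ against $dV$. We write $\Delta=\tr_\omega\ddc$, and $d\lambda$ for Lebesgue measure in a chart. With our normalization $(\ddc\pi|z|^2)^n/n!=d\lambda$. Coordinates are \emph{standard} for a $(1,1)$-form at a point if the form equals $\ddc\pi|z|^2$ there.

We often identify a weight $\phi$ with the function $u=\phi-\phi_\infty$. Then $\mu_\phi=e^udV$, and the relevant Hilbert space is
\[
\HH_k(u)=\Big\{s\in H^0(X,L^k):\ \|s\|_u^2:=\int|s|^2e^{-(k-1)u}<\infty\Big\}.
\]
For a closed subspace $W\subset\HH_k(u)$ with orthonormal basis $(s_i)$, put
\[
\beta_W(u)=\frac1k\log\Big(k^{-n}\sum_i|s_i|^2\Big),\qquad B_W(u)=e^{k\beta_W(u)-(k-1)u}.
\]
For $W=\HH_k(u)$ we write $\beta_k(u)$ and $B_k(u)$. The function $\beta_W(u)$ is $\omega$-plurisubharmonic ($\omega$-psh) if $W\ne0$, and it is continuous with values in $[-\infty,\infty)$. By the extremal characterization of the kernel, $\beta_W\le\beta_k$, and both maps satisfy
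\begin{equation}\label{eq:mono}
u\le v\ \Longrightarrow\ \beta(u)\le\beta(v),\qquad \beta(u+c)=\beta(u)+\Big(1-\frac1k\Big)c\quad(c\in\mathbb R).
\end{equation}
We shall also use the trace formula and H\"older's inequality in the forms
\begin{equation}\label{eq:trace}
\int B_W(u)=k^{-n}\dim W,\qquad \int|s|^{2/k}\le\|s\|_u^{2/k}\Big(\int e^u\Big)^{1-1/k}.
\end{equation}

A function $w:X\to[-\infty,\infty)$ is \emph{regular} if it is continuous, $\{w=-\infty\}$ has measure zero, and $w$ is smooth elsewhere. Inequalities for $\ddc w$ are understood on $\{w>-\infty\}$, where we also set $\MA(w)=(\omega+\ddc w)^n/\omega^n$. For instance $\frac1k\log\sum_{i\le N}|s_i|^2$ is regular and $\omega$-psh if the $s_i$ are not all zero.

\subsection{Analysis on complete manifolds}
Since the Ricci curvature is bounded below, \cite[Chapter~I, Theorem~4.2]{SY} provides a smooth proper function $r\ge0$ with bounded gradient and bounded Laplacian, which dominates a positive multiple of the distance to a fixed point. After rescaling $r$ and applying Bishop's volume comparison, we have for some $C,\Lambda>0$
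\begin{equation}\label{eq:r}
|\dbar r|\le1,\qquad|\Delta r|\le C,\qquad\int e^{-\Lambda r}<\infty .
\end{equation}

\begin{lemma}[Andreotti--Vesentini, H\"ormander]\label{lem:Hor}
Let $0<\delta\le k-1$, and let $w$ be regular with $\ddc w\ge-(k-1-\delta)\omega$. If $f$ is a $\dbar$-closed $L^k$-valued $(0,1)$-form with $\int|f|^2e^{-w}<\infty$, there is $\tau$ with $\dbar\tau=f$ and
\[
\int|\tau|^2e^{-w}\le\frac{C_0}\delta\int|f|^2e^{-w},
\]
where $C_0$ depends only on $n$.
\end{lemma}

\begin{proof}
The curvature of $L^k\otimes K_X^{-1}$ with the extra weight $w$ is $k\omega+\Ric(\omega)+\ddc w\ge\delta\omega$. For smooth $w$ the statement is thus \cite[Chapter~VIII, Theorem~4.5]{Dem}. In general, the regularized maxima of $w$ and $-j$ are smooth, satisfy the same curvature bound and decrease to $w$. We take a weak limit of the corresponding solutions.
\end{proof}

The next lemma is the usual peak section estimate \cite{Tian}.

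\begin{lemma}\label{lem:peak}
Let $G$ be regular with $\omega+\ddc G\ge\delta\omega$ for some $\delta\in(0,1]$. Then $B_k(G)\ge\MA(G)-o(1)$ as $k\to\infty$, locally uniformly on $\{G>-\infty\}$.
\end{lemma}

\begin{proof}
Let $G(x)>-\infty$. Take coordinates centered at $x$ and standard for $\omega+\ddc G$ at $x$, and a holomorphic frame $\sigma$ of $L$ with $G-\log|\sigma|^2=\pi|z|^2+O(|z|^3)$. If $\chi$ is a cut-off function with small support, equal to $1$ near $x$, then
\[
\|\chi\sigma^k\|_G^2=(1+o(1))\frac{e^{G(x)}}{k^n\MA(G)(x)},\qquad\int|\dbar(\chi\sigma^k)|^2e^{-(k-1)G}=O(e^{-ck})
\]
for some $c>0$. Lemma~\ref{lem:Hor}, with $w=(k-1)G$, gives $\tau$ such that $s=\chi\sigma^k-\tau$ is holomorphic and $\|\tau\|_G^2=O(e^{-ck})$. Near $x$ the function $\tau/\sigma^k$ is holomorphic, and the mean value inequality on $\{|z|<k^{-1/2}\}$ shows that it is $o(1)$ at $x$. Hence $|s(x)|^2=(1+o(1))e^{kG(x)}$, which proves the estimate. All choices can be made locally uniformly in $x$.
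\end{proof}

\section{Integrable sections and subsolutions of finite volume}\label{sec:integrable}

\subsection{Exponential decay}
Agmon-type estimates for Bergman projections are well known; see \cite{MM,BDS} and the references there. We need a version for singular weights, with the precise dependence on the curvature. It follows from Lemma~\ref{lem:Hor} by a Hilbert space argument.

\begin{lemma}\label{lem:Agmon}
Let $w$ and $\delta$ be as in Lemma~\ref{lem:Hor}, and put $\alpha=c_0\sqrt\delta$ with $c_0=(4C_0)^{-1/2}$. Let $\HH$ be the space of holomorphic sections of $L^k$ in $L^2(e^{-w}dV)$. Then the sections $s\in\HH$ with $\int|s|^2e^{-w+\alpha r}<\infty$ are dense in $\HH$.
\end{lemma}

\begin{proof}
Norms and projections refer to $L^2(e^{-w}dV)$. Let $g$ be a bounded smooth real function with $|\dbar g|\le\alpha/2$. For $a\in[-1,1]$ let $P_a$ be the orthogonal projection onto the closed subspace $e^{ag}\HH$. It depends continuously on $a$ in operator norm, since $g$ is bounded.

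If $\sigma\in e^{ag}\HH$, then $\dbar\sigma=a\,\dbar g\otimes\sigma$. By Lemma~\ref{lem:Hor} the distance from $\sigma$ to $\HH$ is at most $\|\sigma\|/4$. Thus $\|(1-P_0)P_a\|\le1/4$. Now two orthogonal projections with $\|P-Q\|<1$ satisfy $\|P-Q\|=\|(1-P)Q\|$; see \cite[Theorem~I.6.34]{Kato}. So $\|P_a-P_0\|$ takes no value in $(1/4,1)$. It vanishes at $a=0$, hence it is at most $1/4$ for all $a$. In particular $\|P_1-P_{-1}\|\le1/2$.

Let $\sigma\in L^2(e^{-w}dV)$ have compact support, and let $h=P_0\sigma$. Then $e^gh$ is in the range of $P_1$, and $e^g(\sigma-h)$ is orthogonal to $e^{-g}\HH$. Therefore
\[
\|e^gh\|\le\|P_{-1}(e^gh)\|+\|(P_1-P_{-1})(e^gh)\|\le\|e^g\sigma\|+\tfrac12\|e^gh\|,
\]
that is, $\|e^gh\|\le2\|e^g\sigma\|$. Taking $g=\frac\alpha2m\tanh(r/m)$ and letting $m\to\infty$, we get $\int|h|^2e^{-w+\alpha r}<\infty$. Such sections $h$ are dense in $\HH$, because compactly supported $\sigma$ are dense in $L^2(e^{-w}dV)$.
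\end{proof}

\subsection{Density of integrable sections}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We have $\rho_k(s+s')\le4\rho_k(s)+4\rho_k(s')$, so approximation with respect to $\rho_k$ is transitive. It implies convergence in $L^{2/k}_{\rm loc}$, hence locally uniform convergence by the mean value inequality. Moreover $\rho_k(s)\le\int|s|^{2t/k}$ for $1\le t\le k$. For $t>0$ and $b\ge0$ define
\[
\A(t,b)=\Big\{s\in H^0(X,L^k):\ \int|s|^{2t/k}e^{br}<\infty\Big\}.
\]
We must approximate the elements of $\A(k,0)$ by elements of $\A(\theta,0)$. This suffices, since $\int|s|^{2/k}\le\int|s|^{2\theta/k}+\rho_k(s)$.

\smallskip
\textbf{Step 1.} \emph{Let $1<t\le k$ and $\alpha=c_0\sqrt{t-1}$. Every element of $\A(t,0)$ is a $\rho_k$-limit of elements of $\A(t,\alpha/2)$.}

Let $0\le b\le\alpha$ and $0\ne s\in\A(t,b)$. Put $w=(1-t/k)\log|s|^2$, with $w=0$ if $t=k$. Then $\ddc w\ge-(k-t)\omega$ and $\int|s|^2e^{-w}=\int|s|^{2t/k}<\infty$. Lemma~\ref{lem:Agmon}, with $\delta=t-1$, gives holomorphic sections $s_m$ such that
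\[
\int|s_m-s|^2e^{-w}\to0,\qquad\int|s_m|^2e^{-w+\alpha r}<\infty .
\]
Set $b'=\frac tk\alpha+(1-\frac tk)b$. H\"older's inequality yields
\begin{align*}
\int|s_m|^{2t/k}e^{b'r}&\le\Big(\int|s_m|^2e^{-w+\alpha r}\Big)^{t/k}\Big(\int|s|^{2t/k}e^{br}\Big)^{1-t/k}<\infty,\\
\int|s_m-s|^{2t/k}&\le\Big(\int|s_m-s|^2e^{-w}\Big)^{t/k}\Big(\int|s|^{2t/k}\Big)^{1-t/k}\to0 .
\end{align*}
So the elements of $\A(t,b)$ are limits of elements of $\A(t,b')$. The iterates of $b\mapsto b'$, starting from $0$, tend to $\alpha$. They exceed $\alpha/2$ after finitely many steps, which proves the claim.

\smallskip
\textbf{Step 2.} \emph{If $\Lambda/(\Lambda+b)\le q<1$, then $\A(t,b)\subset\A(qt,0)$.} Indeed $qb/(1-q)\ge\Lambda$, so by \eqref{eq:r}
\[
\int|s|^{2qt/k}\le\Big(\int|s|^{2t/k}e^{br}\Big)^q\Big(\int e^{-qbr/(1-q)}\Big)^{1-q}<\infty .
\]

\smallskip
\textbf{Step 3.} Put $c_1=c_0/(2\Lambda)$. By the first two steps, the elements of $\A(t,0)$ are limits of elements of $\A(t',0)$ whenever
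\begin{equation}\label{eq:descent}
1<t\le k,\qquad\frac t{1+c_1\sqrt{t-1}}\le t'\le t .
\end{equation}
Fix $t_0\in(1,2]$ with $t_0-1<c_1^2$, and set
\[
\theta=\frac{t_0}{1+c_1\sqrt{t_0-1}} .
\]
Then $\theta<1$, and $\theta$ does not depend on $k$. As long as $t\ge t_0$, \eqref{eq:descent} allows us to divide $t$ by any number between $1$ and $1+c_1\sqrt{t_0-1}$. We can therefore go from $t=k$ to $t=t_0$ in finitely many steps, and from $t_0$ to $\theta$ in one more.
\end{proof}

\subsection{Approximate subsolutions}
From now on $\theta$ is the constant of Theorem~\ref{thm:density}.

\begin{lemma}\label{lem:Runge}
Let $E\subset X$ be compact and $\eta>0$. There is a regular function $H$ with $\omega+\ddc H\ge0$, which vanishes near $E$ and satisfies
\[
\int e^{\theta H}<\infty,\qquad\int_{\{H>1\}}e^H\,dV\le\eta .
\]
\end{lemma}

\begin{proof}
Let $F$ be a compact neighborhood of $E$. Let $\chi:X\to[0,1]$ be smooth, equal to $1$ near $E$ and supported in the interior of $F$. Fix $\kappa\in(0,1)$ with $4\kappa\,\ddc\chi\ge-\omega$.

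By Lemma~\ref{lem:peak} with $G=0$, for $k$ large and every $x\in F$ there is a section $s$ with $\|s\|_0=1$ and $|s(x)|\ge3$. Cauchy's estimates on coordinate balls of radius $1/k$ show that every section with $\|s\|_0=1$ satisfies $|s|^2\le Ck^{2n}$ and $|d|s|^2|\le Ck^{2n+1}$ near $F$. Using a net in $F$, we find sections $s_1,\dots,s_N$ of norm $1$, with $N\le k^C$, such that $\max_i|s_i|\ge2$ on $F$. By Theorem~\ref{thm:density} there are $s_i'\in\A(\theta,0)$ with
\[
|s_i'-s_i|\le1\ \text{ on }F,\qquad\sum_i\rho_k(s_i'-s_i)\le\eta/4 .
\]
Let $\tilde H=\frac1k\log\sum_i|s_i'|^2$. Then $\int e^{\theta\tilde H}\le\sum_i\int|s_i'|^{2\theta/k}<\infty$, and $0\le\tilde H\le\kappa$ on $F$ for $k$ large.

At a point where $\tilde H>1$, there is an index $i$ for which $|s_i|^2$ or $|s_i'-s_i|^2$ is at least $e^{k\tilde H}/(4N)$. This number exceeds $1$ for $k$ large. In the first case $e^{\tilde H}\le4Ne^{1-k}|s_i|^2$. In the second case $|s_i'-s_i|\ge1$ and $e^{\tilde H}\le(4N)^{1/k}|s_i'-s_i|^{2/k}$. Hence, for $k$ large,
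\[
\int_{\{\tilde H>1\}}e^{\tilde H}dV\le4N^2e^{1-k}+(4N)^{1/k}\eta/4\le\eta .
\]

Let $\widetilde{\max}$ be a regularized maximum which exceeds $\max$ by at most $\kappa$, and agrees with it when the arguments differ by at least $\kappa$. Define
\[
H=\widetilde{\max}\big(\tilde H-2\kappa,\ 4\kappa(\chi-1)\big)\ \text{ on }F,\qquad H=\tilde H-2\kappa\ \text{ on }X\setminus F .
\]
The two definitions agree near $\partial F$. Both arguments of $\widetilde{\max}$ are $\omega$-psh, so $H$ is too. Finally $H=0$ near $E$ and $H\le1$ on $F$.
\end{proof}

\begin{proposition}\label{prop:sub}
Let $E\subset X$ be compact and $\varepsilon>0$. There is a regular function $G$ such that $\omega+\ddc G\ge(1-\theta)\omega$, $|G|\le\varepsilon$ on $E$, and
\[
\int e^G<\infty,\qquad\int\big(e^G-\MA(G)\big)_+\le\varepsilon .
\]
\end{proposition}

\begin{proof}
Let $H_1$ be given by Lemma~\ref{lem:Runge} for $(E,1)$, and $H_2$ for $(E',\eta)$. The compact set $E'\supset E$ and the numbers $\eta>0$ and $a\in(0,1)$ will be chosen below. Set
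\[
G=\theta aH_1+\theta(1-a)H_2+n\log(1-a).
\]
Then $\omega+\ddc G\ge(1-\theta)\omega$, and $G=n\log(1-a)$ on $E$. By convexity $e^G\le e^{\theta H_1}+e^{\theta H_2}$, which is integrable. We estimate $D=(e^G-\MA(G))_+$ on three regions.

On $E'$ we have $\MA(G)\ge(1-a)^n$ and $e^G\le(1-a)^n(1+ae^{\theta H_1})$. Hence $D\le ae^{\theta H_1}$.

On $\{H_2\le1\}\setminus E'$ we have $e^G\le e^{1+\theta aH_1}$ and $\MA(G)\ge(1-\theta)^n$. Where $D\ne0$, the function $H_1$ is therefore bounded below by a constant depending only on $a$, $\theta$ and $n$. It follows that $D\le C_ae^{\theta H_1}$, with $C_a$ independent of $E'$ and $\eta$.

The set $\{H_2>1\}$ does not meet $E'$, and on it $D\le e^{\theta H_1}+e^{H_2}$.

Altogether,
\[
\int D\le a\int e^{\theta H_1}+(C_a+1)\int_{X\setminus E'}e^{\theta H_1}dV+\eta .
\]
We choose first $a$ small, then $E'$ large, and then $\eta$ small.
\end{proof}

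\section{Convergence of the iteration}\label{sec:convergence}

Call a weight $\psi$ \emph{sub-balanced} at level $k$ if $\psi\le\beta_k(\psi)$. In that case $\beta_k(\psi)$ is sub-balanced too, by \eqref{eq:mono}.

The weight $\phi_{k,0}$ is lower semicontinuous, and locally bounded above by the mean value inequality. If $s$ is allowed in \eqref{eq:NS}, then $\frac1k\log|s|^2\le\phi_{k,0}$. So the squared norm of $s$ for the weight $\phi_{k,0}$ is at most $k^{-n}$, and $\frac1k\log|s|^2\le\beta_k(\phi_{k,0})$. Thus $\phi_{k,0}$ is sub-balanced, and the $\phi_{k,j}$ form a nondecreasing sequence of sub-balanced weights.

\subsection{The upper bound}
In the next two lemmas we fix local coordinates and a frame of $L$, so that weights and sections become functions.

\begin{lemma}\label{lem:Jensen}
Let $\gamma$ be a radial probability density, positive and continuous on a closed ball centered at $x$ and zero outside it. Let $\xi$ be a smooth weight near this ball, and write $\mu_\xi=m_\xi\,d\lambda$. Let $\psi$ be sub-balanced at level $k$. If $\psi-\xi\le M$ on the ball, with equality at $x$, then
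\begin{equation}\label{eq:Jensen}
M\le k\int\big(\xi-\xi(x)\big)\gamma\,d\lambda-\int\log\frac{k^nm_\xi}\gamma\,\gamma\,d\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $s$ have norm at most $1$ for $\psi$. The integral of $|s|^2e^{-k\xi}m_\xi\,d\lambda$ over the ball is then at most $e^{(k-1)M}$. The sub-mean value inequality and Jensen's inequality give
\[
\log|s(x)|^2\le\int\log|s|^2\,\gamma\,d\lambda\le(k-1)M+k\int\xi\gamma\,d\lambda-\int\log\frac{m_\xi}\gamma\,\gamma\,d\lambda .
\]
The supremum of the left side over $s$ is at least $k\psi(x)+n\log k=k\xi(x)+kM+n\log k$.
\end{proof}

\begin{lemma}\label{lem:apriori}
Sub-balanced weights are locally bounded above, uniformly in the weight and in $k$. The supremum $\phi_k$ of all sub-balanced weights at level $k$ is balanced.
\end{lemma}

\begin{proof}
Replacing $\psi$ by $\beta_k(\psi)$, we may assume that $\psi$ is continuous and not identically $-\infty$. Work in a chart containing the closed unit ball, and let $\xi=-2n\log(1-|z|^2)$. Then $\psi-\xi$ attains its maximum $M$ at a point $x$ of the open ball. Put $\delta=1-|x|^2$, and let $\gamma$ be uniform on the ball with center $x$ and radius $\delta/(4\sqrt k)$. On this ball $1-|z|^2$ is comparable to $\delta$. So the second derivatives of $\xi$ are $O(\delta^{-2})$ and $m_\xi\ge c\,\delta^{-2n}$, while $\gamma=C(n)k^n\delta^{-2n}$. Both terms in \eqref{eq:Jensen} are therefore bounded above independently of $k$, $x$ and $\psi$. This proves the first claim.

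The weight $\phi_k$ is a supremum of continuous ones, so it is Borel. It is sub-balanced by \eqref{eq:mono}. Hence $\beta_k(\phi_k)$ is sub-balanced, and $\beta_k(\phi_k)\le\phi_k$ by maximality.
\end{proof}

\begin{proposition}\label{prop:upper}
For every compact set $E$ we have $\limsup_k\sup_E(\phi_k-\phi_\infty)\le0$.
\end{proposition}

\begin{proof}
For $R\ge1$ large, let $U=\{r<R\}\Subset X$ and $f=-2n\log(1-r/R)\ge0$. By \eqref{eq:r},
\begin{equation}\label{eq:barrier}
n+\Delta f\le(n+C/R)\,e^{f/n}\quad\text{on }U,
\end{equation}
with $C$ independent of $R$. Let $\xi=\phi_\infty+f$ and $M_k=\sup_U(\phi_k-\xi)$. Consider the $k$ for which $M_k\ge0$. The supremum is attained at a point $x_k$, since $\phi_k=\beta_k(\phi_k)$ is continuous. By Lemma~\ref{lem:apriori} the values $f(x_k)$ are bounded, so the points $x_k$ stay in a compact subset of $U$.

Take coordinates centered at $x_k$ and standard for $\omega$ at $x_k$, obtained by affine changes from a fixed finite atlas. Put $a=e^{-f(x_k)/n}$. Let $\gamma$ be the Gaussian $(k/a)^ne^{-\pi k|z|^2/a}$, truncated to a ball of fixed small radius and renormalized. Taylor's formula gives
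\begin{gather*}
k\int\big(\xi-\xi(x_k)\big)\gamma\,d\lambda=a\big(n+\Delta f(x_k)\big)+o(1),\\
\int\gamma\log\gamma\,d\lambda=n\log\frac ka-n+o(1),\qquad\int\gamma\log m_\xi\,d\lambda=f(x_k)+o(1).
\end{gather*}
Since $n\log a+f(x_k)=0$, the inequalities \eqref{eq:Jensen} and \eqref{eq:barrier} give
\[
M_k\le a\big(n+\Delta f(x_k)\big)-n+o(1)\le C/R+o(1).
\]
Finally let $R\to\infty$, and note that $f\to0$ uniformly on $E$.
\end{proof}

\subsection{The lower bound}
The next lemma solves an obstacle problem for $\beta_W$. It replaces the pointwise induction of \cite{Ber09,DT} by an estimate in $L^1$.

\begin{lemma}\label{lem:obstacle}
Let $G$ be regular with $\int e^G<\infty$, and let $W\subset\HH_k(G)$ be a nonzero subspace of finite dimension. There is $v\le G$ such that $W\subset\HH_k(v)$, $v\le\beta_W(v)$, and
\[
\int\big(e^G-e^v\big)\le\int\big(e^G-B_W(G)\big)_+ .
\]
\end{lemma}

\begin{proof}
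Put $v_0=G$ and $v_{j+1}=\min(G,\beta_W(v_j))$. We first find a lower barrier. By H\"older's inequality and \eqref{eq:trace},
\[
\int e^{\beta_W(G)}\le\Big(\int B_W(G)\Big)^{1/k}\Big(\int e^G\Big)^{1-1/k}<\infty .
\]
Every $s\in W$ satisfies $|s|^2\le k^n\|s\|_G^2\,e^{k\beta_W(G)}$. Therefore
\[
\|s\|_{v_1}^2\le\|s\|_G^2+\int|s|^2e^{-(k-1)\beta_W(G)}\le A\|s\|_G^2,\qquad A=1+k^n\int e^{\beta_W(G)} .
\]
Hence $\beta_W(v_1)\ge v_1-\frac1k\log A$. By \eqref{eq:mono}, the function $w=v_1-\log A$ satisfies $w\le\min(G,\beta_W(w))$.

By induction the $v_j$ are well defined, decrease, and are all at least $w$. Let $v$ be their limit. The Gram matrices of a basis of $W$ converge by dominated convergence, so
\[
v=\min\big(G,\beta_W(v)\big).
\]
Let $Z=\{v<G\}$. On $Z$ we have $v=\beta_W(v)$, that is, $B_W(v)=e^v$. Outside $Z$ we have $v=G$ and $\beta_W(v)\le\beta_W(G)$, so $B_W(v)\le B_W(G)$. These two functions have the same integral by \eqref{eq:trace}. It follows that $\int_ZB_W(G)\,dV\le\int_ZB_W(v)\,dV=\int_Ze^v\,dV$, and
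\[
\int\big(e^G-e^v\big)=\int_Z\big(e^G-e^v\big)\,dV\le\int_Z\big(e^G-B_W(G)\big)\,dV .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(i)}]
Write $u_k=\psi_k-\phi_\infty$ and $u_{k,j}=\phi_{k,j}-\phi_\infty$. Since $\psi_k\le\phi_k$, the upper bound is Proposition~\ref{prop:upper}.

Fix $E$ and $\varepsilon>0$, and let $G$ be given by Proposition~\ref{prop:sub}. As $e^G$ is integrable, Lemma~\ref{lem:peak} and dominated convergence give
\[
\limsup_{k\to\infty}\int\big(e^G-B_k(G)\big)_+\le\int\big(e^G-\MA(G)\big)_+\le\varepsilon .
\]
For each large $k$, dominated convergence again provides a nonzero finite-dimensional $W\subset\HH_k(G)$ with $\int(e^G-B_W(G))_+\le2\varepsilon$. Lemma~\ref{lem:obstacle} then gives a sub-balanced $v\le G$, depending on $k$, such that
\begin{equation}\label{eq:close}
\int\big(e^G-e^v\big)\le2\varepsilon .
\end{equation}

Let $m=\max(1,\int e^G)$. If $\|s\|_v\le1$, then $\int|s|^{2/k}\le m$ by \eqref{eq:trace}. The definition \eqref{eq:NS} gives $\frac1k\log|s|^2\le u_{k,0}+\log(mk^n)$, whence
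\[
v\le\beta_k(v)\le u_{k,0}+\log(mk^n).
\]
We apply $\beta_k$ repeatedly, using \eqref{eq:mono} and the fact that $v$ is sub-balanced. This gives
\[
v\le u_{k,j}+\Big(1-\frac1k\Big)^j\log(mk^n)\qquad(j\ge0).
\]
For either choice of $\psi_k$ we conclude that $u_k\ge v-k^{-1}\log(mk^n)$. Together with \eqref{eq:close} and $|G|\le\varepsilon$ on $E$, this yields
\[
\limsup_{k\to\infty}\int_E\big(1-e^{u_k}\big)_+dV\le\varepsilon\int_EdV+2\varepsilon .
\]
Since $\varepsilon$ is arbitrary and the upper bound is known, $e^{u_k}\to1$ in $L^1_{\rm loc}$. In particular $u_k\to0$ locally in measure. The $u_k$ are $\omega$-psh and locally uniformly bounded above. The compactness theorem for psh functions \cite[Theorems~3.2.12 and~4.1.8]{Hor} gives $u_k\to0$ in $L^p_{\rm loc}$ for all $p<\infty$.
\end{proof}

\subsection{Convergence of the metrics}

\begin{proposition}\label{prop:metric}
Let $u_k=\beta_{W_k}(u_k^-)$, where $u_k^-\le u_k$ and $W_k$ is a closed subspace of $\HH_k(u_k^-)$. If $u_k\to0$ in $L^1_{\rm loc}$, then $\omega_k=\omega+\ddc u_k$ converges to $\omega$ in total variation on compact sets.
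\end{proposition}

\begin{proof}
Fix a chart, a frame of $L$, and a test function $\chi\ge0$ supported in the chart. Write $\psi_k=\phi_\infty+u_k$ for the local weights. Choose matrices $A_x$, smooth in $x$, such that $A_x^*\omega(x)=\ddc\pi|z|^2$. For $x\in\operatorname{supp}\chi$ we use the rescaled variable $z$ given by
\[
y=x+k^{-1/2}A_xz .
\]
Let $\gamma_k$ be the probability measure proportional to $e^{-\pi|z|^2}d\lambda(z)$ on $\{|z|\le k^{1/4}\}$. Terms $o(1)$ are uniform in $x$.

\smallskip
\textbf{Step 1.} Set
\[
a_k(x)=k\int\big(\psi_k(y)-\psi_k(x)\big)\,d\gamma_k(z),\qquad b_k(x)=\int|u_k(y)|\,d\gamma_k(z).
\]
We claim that
\begin{equation}\label{eq:ab}
\int\chi\,(a_k-n)\,d\lambda\to0,\qquad\int\chi\,b_k\,d\lambda\to0 .
\end{equation}
For small $\zeta\in\mathbb C^n$, a change of variables gives $\int\chi(x)u(x+A_x\zeta)\,d\lambda(x)=\int\chi_\zeta u\,d\lambda$ for all $u\in L^1_{\rm loc}$. Here $\chi_\zeta$ is smooth in all variables, $\chi_0=\chi$, and the supports lie in a fixed compact set $F$. This proves the second limit. Since $\gamma_k$ is even and has bounded second moments, $k\int(\chi_{z/\sqrt k}-\chi)\,d\gamma_k(z)$ is uniformly bounded. So the contribution of $u_k$ to $\int\chi a_k\,d\lambda$ is $O(\|u_k\|_{L^1(F)})$. By Taylor's formula, the contribution of $\phi_\infty$ to $a_k(x)$ is $n+o(1)$. This proves \eqref{eq:ab}.

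\smallskip
\textbf{Step 2.} Let $S=(s_i)$ be the $\ell^2$-valued holomorphic map given by an orthonormal basis of $W_k$, so that $|S|^2=k^ne^{k\psi_k}$ in the frame. For $x$ with $S(x)\ne0$, the section $\sigma=\langle S(\cdot),S(x)\rangle/|S(x)|$ has norm $1$ for $u_k^-$. Since $u_k^-\le u_k$,
\begin{equation}\label{eq:repro}
k^n\int\frac{|\sigma|^2}{|S|^2}\,e^{u_k}=\|\sigma\|_{u_k}^2\le1 .
\end{equation}
Define functions of $z$ by
\[
g=\frac{\sigma(y)}{\sigma(x)},\qquad q=\log\frac{|S(y)|^2}{|\sigma(y)|^2},\qquad h=\pi|z|^2-q+u_k(y).
\]
Then $g$ is holomorphic with $g(0)=1$, so $l_k(x):=\int\log|g|^2d\gamma_k\ge0$. Also
\[
q=k\big(\psi_k(y)-\psi_k(x)\big)-\log|g|^2 .
\]
We have $k^ndV(y)=(1+o(1))\,d\lambda(z)$ on the support of $\gamma_k$, so \eqref{eq:repro} gives $\int e^hd\gamma_k\le1+o(1)$. On the other hand, $\int h\,d\gamma_k\ge n-a_k+l_k-b_k-o(1)$. Consequently
\[
0\le d_k(x):=b_k(x)+l_k(x)+\int\big(e^h-1-h\big)\,d\gamma_k\le a_k(x)-n+2b_k(x)+o(1).
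\]
By \eqref{eq:ab}, $\int\chi d_k\,d\lambda\to0$.

\smallskip
\textbf{Step 3.} Suppose that $d_k(x_k)\to0$ along a subsequence, with $x_k\in\operatorname{supp}\chi$. We show that $\omega_k(x_k)-\omega(x_k)\to0$ along it.

Since $e^h-1-h\ge c\min(h^2,|h|)$, the functions $h$ tend to $0$ in $L^1_{\rm loc}(\mathbb C^n)$. So do the functions $z\mapsto u_k(y)$, because $b_k(x_k)\to0$. Hence $q\to\pi|z|^2$ in $L^1_{\rm loc}$.

If $g$ had a zero in the unit ball, Lelong's inequality would bound from below the area of its zero divisor in $\{|z|<2\}$. By Jensen's formula, the means of $\log|g|^2$ on the spheres of radius at least $3$ would then exceed a constant $c(n)>0$. The means on the other spheres are nonnegative, so this is incompatible with $l_k(x_k)\to0$. Thus for large $k$ the map $\Phi=S(y)/\sigma(y)$ is holomorphic on the unit ball, and $e^q=|\Phi|^2$.

The psh functions $q$ converge in $L^1$, so they are uniformly bounded above on $\{|z|\le1/2\}$. Cauchy's estimates for $\Phi$ bound $e^q$ in $\mathcal C^3$ near $0$. Therefore $q\to\pi|z|^2$ in $\mathcal C^2$ near $0$. As $\ddc q(0)=A_{x_k}^*\omega_k(x_k)$, the claim follows.

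\smallskip
\textbf{Step 4.} Write $\omega_k=\omega_k'+\omega_k''$, where $\omega_k'$ is the restriction of the positive current $\omega_k$ to the complement of the analytic set $\{S=0\}$. Steps 2 and 3 show that the forms $\omega_k'$ converge to $\omega$ locally in measure. Since $u_k\to0$ in $L^1_{\rm loc}$, we also have $\int\chi\,\omega_k\wedge\omega^{n-1}\to\int\chi\,\omega^n$. Fatou's lemma now gives
\[
\int\chi\,\omega_k''\wedge\omega^{n-1}\to0,\qquad\int\chi\,\omega_k'\wedge\omega^{n-1}\to\int\chi\,\omega^n .
\]
By Scheff\'e's lemma $\chi\tr_\omega\omega_k'$ converges in $L^1$. The coefficients of a positive form are dominated by its trace, so $\chi\omega_k'\to\chi\omega$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(ii)} and Theorem~\ref{thm:KE}]
We have $\phi_k=\beta_k(\phi_k)$, and $\phi_{k,j}=\beta_k(\phi_{k,j-1})$ with $\phi_{k,j-1}\le\phi_{k,j}$. So (ii) follows from (i) and Proposition~\ref{prop:metric}.

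For Theorem~\ref{thm:KE}, take $L=K_X$, any $\Omega$, and $\phi_L=\log\Omega$. Then $\ddc\phi_L+\Ric(\Omega)=0$, the measure $\mu_\phi=e^\phi/n!$ does not depend on $\Omega$, and $\phi_\infty=\log\omega_{\rm KE}^n$ solves \eqref{eq:MA}. The convergence $e^{u_k}\to1$ in $L^1_{\rm loc}$ was obtained in the proof of (i).
\end{proof}

\begin{remark}
Finitely many sections suffice at each level. With $W$ and $v$ as in the proof of (i), the iterates $\beta_W^j(v)$ increase and stay below $\phi_k-\phi_\infty$. As $W$ has finite dimension, their limit is a fixed point of $\beta_W$. A diagonal argument in $E$ and $\varepsilon$ gives finite-dimensional spaces $W_k$ whose fixed points satisfy (i), hence (ii) by Proposition~\ref{prop:metric}. So $\omega$ is a limit of rescaled pull-backs of Fubini--Study metrics under balanced meromorphic maps to finite-dimensional projective spaces.
\end{remark}

\section{Tsuji's iteration near a cusp}\label{sec:cusp}

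On the punctured disc we trivialize $K_X$ by $dz$. Up to constant factors, $e^{\phi_{\rm KE}}=|z|^{-2}(\log|z|^2)^{-2}$, and the squared norm of $f\,dz^k$ for a weight $\tau$ is $\int|f|^2e^{-(k-1)\tau}d\lambda$.

\begin{proof}[Proof of Proposition~\ref{prop:cusp}]
We claim that for every $k\ge k_0$ there is $C_k$ such that
\begin{equation}\label{eq:pole}
e^{(k-1)\tau_k}\le C_k|z|^{-2(k_0-1)}\qquad\text{for }0<|z|\le1/2 .
\end{equation}
For $k=k_0$ this follows from the hypothesis. Assume it holds for $k$, and let $f\,dz^k$ have norm at most $1$ for $\tau_k$. Then $z^{k_0-1}f$ is bounded in $L^2$ near the origin, so it extends holomorphically. It is bounded on $\{|z|\le1/2\}$ by a constant independent of $f$. Taking the supremum over $f$ gives \eqref{eq:pole} for $k+1$.

Hence $\tau_{k+1}+\frac{k_0-1}k\log|z|^2$ extends as a subharmonic function to the disc. Suppose that $\tau_k\to\phi_{\rm KE}$ in $L^1_{\rm loc}(X)$. Then these functions are uniformly bounded above on $\{|z|=1/2\}$, and so on $\{|z|\le1/2\}$ by the maximum principle. Their limit $\phi_{\rm KE}$ would then be bounded above near $0$, which is false.
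\end{proof}

\begin{remark}\label{rem:cusp}
The largest balanced weight of the disc is still balanced on the punctured disc, since square integrable sections extend across the origin. Balanced weights are thus not unique, and the initial weight in Theorem~\ref{thm:main} matters.

The convergence in Theorem~\ref{thm:KE} is not uniform on the punctured disc. A sub-balanced weight stays sub-balanced when restricted to an open subset. Applying Lemma~\ref{lem:apriori} to the disc of center $z$ and radius $|z|$, and rescaling, we get $e^{\phi_k}\le C|z|^{-2}$ near $0$. The argument above then gives $e^{k\phi_k}\le C_k|z|^{-2(k-1)}$. So for every $k$ we have $\phi_k-\phi_{\rm KE}\to-\infty$ at the puncture.
\end{remark}

\end{document}
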